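\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\bin}{\{\pm1\}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\out}{out}

\title{Slicing almost all edges of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How many hyperplanes does it take to slice all but an $\eps$-fraction of the edges of the hypercube $\bin^n$? A family of $O(\sqrt{n\log(1/\eps)})$ parallel hyperplanes suffices. We prove that $\Omega(\sqrt{n\log(1/\eps)}/\log\log(1/\eps))$ hyperplanes are necessary, for arbitrary real coefficients and all $e^{-n}\le\eps\le e^{-2}$. The gap between the two bounds is independent of the dimension. At one end of the range, $O(\sqrt n)$ hyperplanes always miss a constant fraction of the edges. At the other end, slicing every edge requires $\Omega(n/\log n)$ hyperplanes, which is within a logarithm of the conjectured linear bound.
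\end{abstract}

\maketitle

\section{Introduction}

Two points of $\bin^n$ form an edge of the hypercube if they differ in a single coordinate. A hyperplane $\{x\in\R^n\mid\ang{a,x}=b\}$ \emph{slices} an edge if its two endpoints lie strictly on opposite sides of the hyperplane.

How many edges can $k$ hyperplanes slice? O'Neil~\cite{ONeil} answered this for $k=1$ in 1971, and his result shows that one hyperplane slices at most a $1/\sqrt n$-fraction of the edges. For larger $k$, the question has been studied by computer in small dimensions~\cite{EZ,Soiffer}. Its best known special case asks for the least number $S(n)$ of hyperplanes that slice every edge. Both questions are closely tied to threshold circuits for the parity function, see~\cite{Saks,PS}.

The value of $S(n)$ is conjectured to be $\Theta(n)$. Soiffer et al.~\cite{Soiffer} recently showed $S(n)\le 4n/5+O(1)$, improving a construction of Paterson. Linear lower bounds are known for normal vectors with non-negative entries~\cite{AZ,GL}, with entries $\pm1$~\cite{ABCO}, and with bounded integer entries~\cite{SX2}. For unrestricted hyperplanes, Yehuda and Yehudayoff~\cite{YY} were the first to beat O'Neil's exponent $1/2$. Up to logarithmic factors, the exponent was then raised to $2/3$ by Klein~\cite{Klein}, to $13/19$ by Sauermann and Xu~\cite{SX}, and to $8/9$ by Xie~\cite{Xie}, whose preprint is also listed under a title announcing $n^{1-o(1)}$.

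Much less is known when a small fraction of the edges may be missed. Consider the parallel hyperplanes $x_1+\dots+x_n=s$ for the integers $s\equiv n-1\pmod 2$ with $|s|\le\sqrt{2n(m+1)}$. For $m\ge2$ there are at most $3\sqrt{nm}$ of them, and by Hoeffding's inequality they miss less than an $e^{-m}$-fraction of the edges. To our knowledge, the literature does not even rule out that $O(\sqrt n)$ hyperplanes can slice a $(1-o(1))$-fraction of the edges.

We show that the parallel construction is optimal up to a factor $O(\log m)$, throughout the whole range.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds whenever $2\le m\le n$. Any collection of at most
\[c\cdot\frac{\sqrt{nm}}{\log m}\]
hyperplanes in $\R^n$ leaves more than an $e^{-m}$-fraction of the edges of $\bin^n$ unsliced.
\end{theorem}

In other words, for $t\ge2$ up to a small multiple of $\sqrt n/\log n$, any $t\sqrt n$ hyperplanes miss an $\exp(-O(t^2\log^2t))$-fraction of the edges, while parallel hyperplanes can achieve $\exp(-\Omega(t^2))$. Taking $m=n$ gives $S(n)=\Omega(n/\log n)$. We do not know how to remove the factor $\log m$, so the conjecture $S(n)=\Theta(n)$ remains open.

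Kane and Williams~\cite{KW} proved that depth-two threshold circuits need $\Theta(\sqrt n)$ gates to compute parity on $99\%$ of the inputs. For error $\eps$, it is known that $O(\sqrt{n\log(1/\eps)})$ gates suffice~\cite[Theorem~3.5]{CSS}. Theorem~\ref{thm:main} nearly matches this upper bound, for an arbitrary top gate.

\begin{corollary}\label{cor:parity}
Let $2\le m\le n$, and let $f\colon\bin^n\to\bin$ be any function of the outputs of $k$ linear threshold gates. If $f$ differs from parity on at most a $\frac12e^{-m}$-fraction of the inputs, then $k>c\sqrt{nm}/\log m$.
\end{corollary}

\subsection{Paper organization}
Section~\ref{sec:overview} explains the ideas of the proof, and Section~\ref{sec:prelim} collects definitions and three lemmas, which are proved in Appendix~\ref{app}. Section~\ref{sec:main} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:parity} from two propositions. These are proved in Sections~\ref{sec:spectral} and~\ref{sec:construct}.

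\section{Proof Overview}\label{sec:overview}

The earlier lower bounds \cite{YY,Klein,SX,Xie} construct a point of the solid cube that is far from most of the hyperplanes, and round it to a vertex. We instead encode the hyperplanes in a vector-valued polynomial and compare eigenvalues.

Write $H_i=\{x\mid\ell_i(x)=0\}$ with $\ell_i(x)=\ang{a_i,x}-b_i$, and suppose for a moment that $|a_{ij}|=1$ for all $i$ and $j$. If $H_i$ slices an edge, then the plane vector $(\ell_i(x),1)$ turns by a constant angle along that edge. Cosines multiply under tensor products, so the map
\[\Phi(x)=(\ell_1(x),1)\otimes\dots\otimes(\ell_k(x),1)\]
of degree $k$ turns by at least a constant angle along every sliced edge. Two hyperplanes slicing the same edge cannot cancel, as they would in the sign of the product $\ell_1\cdots\ell_k$.

Our first step (Proposition~\ref{prop:spectral}) shows that a polynomial map of degree $D\ll n$ hardly turns at all at an $\exp(-O(1+D^2/n))$-fraction of the vertices. Give each edge the cosine of its angle as a weight. Multiplying $\Phi$ by scalar polynomials shows that the eigenvalues of the weighted hypercube are at most $2D$ below those of the unweighted one. This survives the deletion of a small set of vertices, by the dimension count that Aspnes, Beigel, Furst and Rudich~\cite{ABFR} used for voting polynomials. On the other hand, if $\Phi$ turns substantially at every remaining vertex, then the eigenvalues have a Gaussian tail with a smaller variance, which is a contradiction. Low-degree representations of threshold gates go back to Paturi and Saks~\cite{PS}. Multiplication operators and dimension counts for polynomials of bounded degree also drive the recent work~\cite{Gre,OpenAI} on the Gotsman--Linial conjecture.

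The main difficulty, as in \cite{YY}, is that the entries of $a_i$ can have many different scales. A factor $(\ell_i,\sigma)$ is only guaranteed to detect a sliced edge if $\sigma$ has the right size, and a single hyperplane may involve $n$ scales. Our second step (Proposition~\ref{prop:construct}) lets the vertex select the scales. We take a direct sum of many tensor products. In each summand, every hyperplane has a short list of scales, and its $r$-th scale must reserve $2^{r-1}u$ directions for itself, in a fractional sense. The lists have logarithmic length because these sizes double. We choose the coefficients so that, in the summands that dominate at a vertex $x$, the map $\Phi$ turns along the reserved directions and few hyperplanes could extend their lists.

A tiny value of $u$ would handle all hyperplanes, at the cost of a factor $\log n$ in the degree. To lose only $\log m$, we take $u$ of order $n/m^4$. The hyperplanes that are overlooked then affect few directions each. If together they slice many edges at $x$, then many faces of dimension about $m$ through $x$ contain a point where about $m$ hyperplanes meet. Our third step shows that such faces are exponentially rare. It uses a version of O'Neil's bound in higher codimension, which follows from Stanley's proof of the Upper Bound Conjecture for spheres~\cite{Stanley75}.

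\section{Preliminaries}\label{sec:prelim}

\noindent\emph{Notation.} Let $[n]=\{1,\dots,n\}$. Logarithms without a subscript are natural, and $\|\cdot\|$ is the Euclidean norm. For $x\in\bin^n$ and $j\in[n]$, the vertex $x^j$ is obtained by changing the sign of $x_j$. We call the elements of $[n]$ \emph{directions}. A number lies \emph{between} $p$ and $q$ if it belongs to the closed interval with endpoints $p$ and $q$.

\begin{definition}
A \emph{polynomial map of degree at most $D$} is a nowhere zero function $\Phi\colon\bin^n\to\R^N$, for some $N$, whose coordinates are polynomials of degree at most $D$. We define
\[\kappa_\Phi(x,y)=\frac{|\ang{\Phi(x),\Phi(y)}|}{\|\Phi(x)\|\,\|\Phi(y)\|},\qquad \tau_\Phi(x)=\sum_{j=1}^n\big(1-\kappa_\Phi(x,x^j)^2\big),\]
and call $\tau_\Phi(x)$ the \emph{turning} of $\Phi$ at $x$.
\end{definition}

Degrees add under tensor products, and $\kappa_{\Phi\otimes\Psi}=\kappa_\Phi\kappa_\Psi$. In particular, $\tau_{\Phi\otimes\Psi}\ge\max(\tau_\Phi,\tau_\Psi)$, and nowhere zero scalar factors do not affect $\kappa$. For direct sums we have the following inequality.

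\begin{lemma}\label{lem:sum}
Let $\Phi=\bigoplus_\omega\Phi_\omega$ be a finite direct sum of polynomial maps. Then for all $x,y\in\bin^n$,
\[\kappa_\Phi(x,y)^2\le\sum_\omega\frac{\|\Phi_\omega(x)\|^2}{\|\Phi(x)\|^2}\,\kappa_{\Phi_\omega}(x,y)^2.\]
\end{lemma}

The next lemma describes our basic building block.

\begin{lemma}\label{lem:angle}
Let $\ell(x)=\ang{a,x}-b$ and $\sigma>0$, and let $\varphi(x)=(\ell(x),\sigma)$. Let $x\in\bin^n$ satisfy $\ell(x)\ne0$, and let $j\in[n]$.
\begin{enumerate}
\item If $\sigma\ge|\ell(x)|$, then $\kappa_\varphi(x,x^j)^2\le1-\frac15\min(1,a_j^2/\sigma^2)$.
\item If $\sigma$ lies between $|a_j|$ and $|\ell(x)|$, then $\kappa_\varphi(x,x^j)^2\le1-\frac15\min(1,a_j^4/\ell(x)^4)$.
\end{enumerate}
\end{lemma}

Finally, we need to count the faces of the cube that meet an affine subspace. For $M=1$ this is O'Neil's bound, up to the constant.

\begin{lemma}\label{lem:section}
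Let $1\le M\le n$. Let $L\subseteq\R^n$ be an affine subspace of codimension $M$ that meets no face of $[-1,1]^n$ of dimension less than $M$. Then $L$ meets at most $2^n(7\sqrt{n/M})^M$ faces of dimension $M$.
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $H_1,\dots,H_k$ be the hyperplanes, where $H_i$ is the zero set of $\ell_i(x)=\ang{a_i,x}-b_i$. A small perturbation keeps every sliced edge sliced, so we may assume general position in the following sense. All $a_{ij}$ are nonzero. For each $r\le n$, any $r$ of the vectors $a_i$ are linearly independent, and the corresponding hyperplanes have no common point on a face of $[-1,1]^n$ of dimension less than $r$. In particular, $\ell_i(x)\ne0$ for every vertex $x$. We measure the effect of direction $j$ on $\ell_i$ at $x$ by
\[\rho_{ij}(x)=\min\Big(1,\frac{a_{ij}^2}{\ell_i(x)^2}\Big).\]

The first proposition does not involve the hyperplanes. Throughout the paper, let $\eta=e^{-16}/16$.

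\begin{prop}\label{prop:spectral}
For every $\delta\in(0,1)$ there is $C_\delta\ge1$ with the following property. Let $\Phi$ be a polynomial map of degree at most $D$, where $D+\sqrt n\le n/C_\delta$, and orient the edges of the hypercube arbitrarily. Then the set $U$ of vertices $x$ with $\tau_\Phi(x)\le\delta n$ and out-degree at least $\eta n$ satisfies
\[|U|\ge\frac14\exp\Big(-C_\delta\frac{(D+\sqrt n)^2}{n}\Big)\cdot2^n.\]
\end{prop}

The second proposition provides the polynomial map. It says that if this map has small turning at $x$, then after discarding a few directions, every hyperplane close to $x$ is affected by few of the remaining ones.

\begin{prop}\label{prop:construct}
Let $K\ge100$. There are a polynomial map $\Phi$ of degree at most $9k\log K$ and a set $\mathcal E\subseteq\bin^n$ with $|\mathcal E|\le e^{-K}2^n$ such that for every vertex $x\notin\mathcal E$ there is a set $J\subseteq[n]$ with these properties:
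\begin{enumerate}
\item $n-|J|\le10^4\,(\tau_\Phi(x)+n/K)$.
\item If $i\in[k]$ satisfies $\rho_{ij}(x)=1$ for some $j\in J$, then $\sum_{j\in J}\rho_{ij}(x)\le128n/K$.
\end{enumerate}
\end{prop}

We postpone both proofs and turn to the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha=\eta/4$ and $\delta=\eta/(8\cdot10^4)$. We take $M_0$ to be a sufficiently large absolute constant, and then take $c$ sufficiently small. Assume $k\le c\sqrt{nm}/\log m$. If $m\le M_0$, then $k\le\sqrt n/2$, and by O'Neil's bound at least half of the edges are unsliced. So assume $m>M_0$, and set
\[M=\lceil m\rceil\le n,\qquad K=2^{17}M^4/\eta.\]
Then $k\le2c\sqrt{nM}/\log M$ and $\log K\le5\log M$.

Call a vertex $x$ \emph{crowded} if there are a set $G\subseteq[n]$ with $|G|\ge\alpha n$ and indices $i(j)\in[k]$ for $j\in G$ such that, for every $j\in G$,
\[H_{i(j)}\text{ slices }xx^j,\qquad\rho_{i(j)j}(x)=1,\qquad\sum_{j'\in G}\rho_{i(j)j'}(x)\le\frac{128n}{K}.\]
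Call an $M$-dimensional face of $[-1,1]^n$ \emph{special} if it contains a point common to $M$ of the hyperplanes.

\begin{claim}\label{claim:faces}
If $x$ is crowded, then at least $\frac12(\alpha n)^M$ ordered $M$-tuples of distinct directions span a special face through $x$.
\end{claim}

\begin{proof}
Choose $j_1,\dots,j_M\in G$ independently and uniformly at random, and let $i_r=i(j_r)$. For $r\ne s$, Markov's inequality applied to $j_s$ gives
\[\P\Big[\rho_{i_rj_s}(x)\ge\frac1{64M^2}\Big]\le64M^2\cdot\frac{128n}{K|G|}\le\frac{2^{13}M^2}{\alpha K}\le\frac1{2M^2}.\]
So for at least $\frac12(\alpha n)^M$ tuples, we have $|a_{i_rj_s}|<|\ell_{i_r}(x)|/(8M)$ for all $r\ne s$. Fix such a tuple. As $\rho_{i_rj_r}(x)=1$ for all $r$, the $j_r$ are distinct, and so are the $i_r$.

The face through $x$ in these directions consists of the points $z(\theta)=x-2\sum_s\theta_sx_{j_s}e_{j_s}$ with $\theta\in[0,1]^M$, where $e_1,\dots,e_n$ is the standard basis. We have
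\[\frac{\ell_{i_r}(z(\theta))}{\ell_{i_r}(x)}=1-\sum_{s=1}^Mt_{rs}\theta_s,\qquad\text{where }t_{rs}=\frac{2a_{i_rj_s}x_{j_s}}{\ell_{i_r}(x)}.\]
Here $|t_{rs}|<1/(4M)$ for $r\ne s$. Moreover $t_{rr}>1$ because $H_{i_r}$ slices $xx^{j_r}$, and then $t_{rr}\ge2$ because $\rho_{i_rj_r}(x)=1$. Hence the map with coordinates $\theta\mapsto(1-\sum_{s\ne r}t_{rs}\theta_s)/t_{rr}$ sends $[0,1]^M$ to itself. By Brouwer's theorem it has a fixed point $\theta$, and $z(\theta)$ lies on all of $H_{i_1},\dots,H_{i_M}$.
\end{proof}

\begin{claim}\label{claim:crowded}
There are at most $2e^{-M}2^n$ crowded vertices.
\end{claim}

\begin{proof}
By general position and Lemma~\ref{lem:section}, there are at most $\binom kM2^n(7\sqrt{n/M})^M$ special faces. Each face arises from $2^MM!$ pairs consisting of a vertex and an ordered tuple of directions. By Claim~\ref{claim:faces}, the number of crowded vertices is therefore at most
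\[2\cdot2^n\Big(\frac{14k}{\alpha\sqrt{nM}}\Big)^M\le2\cdot2^n\Big(\frac{28c}{\alpha}\Big)^M\le2e^{-M}2^n.\qedhere\]
\end{proof}

We now orient the edges. For each sliced edge, pick a hyperplane $H_i$ slicing it, and orient the edge away from an endpoint $x$ at which $|\ell_i|$ is smallest. If the edge is $xx^j$, then $|\ell_i(x)|+|\ell_i(x^j)|=2|a_{ij}|$, and so $\rho_{ij}(x)=1$. Unsliced edges are oriented arbitrarily.

Let $\Phi$ and $\mathcal E$ be given by Proposition~\ref{prop:construct}. The degree of $\Phi$ is at most $D=90c\sqrt{nM}$. By the choice of $M_0$ and $c$, we have $D+\sqrt n\le\sqrt{nM}/(4C_\delta)\le n/C_\delta$. So Proposition~\ref{prop:spectral} applies, and its set $U$ has size at least $\frac14e^{-M/4}2^n$.

Suppose that $x\in U\setminus\mathcal E$ lies on fewer than $\eta n/2$ unsliced edges. Then at least $\eta n/2$ of the edges oriented away from $x$ are sliced. The set $J$ from Proposition~\ref{prop:construct} satisfies $n-|J|\le10^4(\delta+1/K)n\le\eta n/4$. Thus at least $\alpha n$ of these edges have their direction in $J$, and property (2) of the proposition shows that $x$ is crowded.

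By Claim~\ref{claim:crowded}, it follows that at least
\[\Big(\frac14e^{-M/4}-e^{-K}-2e^{-M}\Big)2^n\ge\frac18e^{-M/4}2^n\]
vertices lie on at least $\eta n/2$ unsliced edges each. The fraction of unsliced edges is therefore at least $\frac\eta{16}e^{-M/4}>e^{-m}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:parity}]
Shift the thresholds slightly so that no vertex lies on the hyperplane of a gate, without changing any output. Then $f$ takes equal values at the endpoints of each unsliced edge, so it differs from parity at one of them. Hence at most $n\cdot\frac12e^{-m}2^n$ of the $n2^{n-1}$ edges are unsliced, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Proof of Proposition~\ref{prop:spectral}}\label{sec:spectral}

Set
\[\gamma=\delta\eta,\qquad C_\delta=\frac{200}{\gamma^2},\qquad\beta=\frac{10(D+\sqrt n)}{\gamma n}.\]
The assumption on $D$ gives $\beta\le\gamma/20$, and our goal is to show $|U|\ge\frac14e^{-2n\beta^2}2^n$. Suppose that this fails, and let $Y=\bin^n\setminus U$. Let $B$ be the symmetric matrix indexed by $Y$ with $B_{xy}=\kappa_\Phi(x,y)$ if $xy$ is an edge, and $B_{xy}=0$ otherwise. We estimate $Z(\theta)=\tr e^{\theta B}$ at $\theta=\beta$ from both sides.

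\begin{claim}\label{claim:lower}
We have $Z(\beta)\ge\frac12e^{-2\beta D}\,2^n\cosh^n\beta$.
\end{claim}

\begin{proof}
Let $A$ be the adjacency matrix of the hypercube, with eigenvalues $\lambda_1\ge\dots\ge\lambda_{2^n}$. Recall that the multilinear monomials of degree $d$ are eigenvectors with eigenvalue $n-2d$. Define $\widetilde B$ like $B$, but without the absolute value in $\kappa_\Phi$. Expanding the exponential as a power series shows $Z(\beta)\ge\tr e^{\beta\widetilde B}$.

Let $r>|U|$ and write $\lambda_r=n-2d$. The functions $q$ of degree at most $d$ that vanish on $U$ form a space of dimension at least $r-|U|$. For such $q$, the function $f(x)=q(x)\|\Phi(x)\|$ is supported on $Y$. If $\Phi_1,\dots,\Phi_N$ are the coordinates of $\Phi$, then each $q\Phi_h$ has degree at most $d+D$, and so
\[\ang{f,\widetilde Bf}=\sum_{h=1}^N\ang{q\Phi_h,A(q\Phi_h)}\ge(n-2d-2D)\sum_{h=1}^N\|q\Phi_h\|^2=(\lambda_r-2D)\|f\|^2.\]
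The map $q\mapsto f$ is linear and injective. By the min--max principle, the $(r-|U|)$-th largest eigenvalue of $\widetilde B$ is at least $\lambda_r-2D$. Hence $Z(\beta)\ge e^{-2\beta D}\sum_{r>|U|}e^{\beta\lambda_r}$. The sum over all $r$ equals $2^n\cosh^n\beta\ge2^n$, and by the Cauchy--Schwarz inequality
\[\sum_{r\le|U|}e^{\beta\lambda_r}\le\big(|U|\cdot2^n\cosh^n(2\beta)\big)^{1/2}\le\big(|U|\cdot2^n\big)^{1/2}e^{n\beta^2}\le\frac12\cdot2^n.\qedhere\]
\end{proof}

For the upper bound we use the Duhamel two-point function from quantum statistical mechanics, see~\cite{DLS}.

\begin{claim}\label{claim:upper}
We have $Z(\beta)\le2^n\exp((1-\gamma)n\beta^2/2)$.
\end{claim}

\begin{proof}
Fix $\theta>0$. The matrix $P=e^{\theta B}/Z(\theta)$ is positive definite with trace $1$. Its diagonal is a probability distribution on $Y$, and in this proof $\E$ denotes expectation with respect to it. For a real matrix $X$ indexed by $Y$, define
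\[|X|_P^2=\int_0^1\tr\big(X^TP^sXP^{1-s}\big)\,ds=\sum_{a,b}X_{ab}^2\int_0^1p_a^sp_b^{1-s}\,ds.\]
On the right, $X$ is written in an orthonormal eigenbasis of $P$, with eigenvalues $p_a$. So $|\cdot|_P$ is a norm, and $|X^T|_P=|X|_P$. The integral $\int_0^1p^sq^{1-s}\,ds$ is at most $(p+q)/2$. It is also at most $e^{16}p+q/16$: for $q\le e^{16}p$ it is at most $\max(p,q)$, and otherwise it equals $(q-p)/\log(q/p)\le q/16$. Consequently
\begin{equation}\label{eq:norm}
|X|_P^2\le\tfrac12\tr\big(P(XX^T+X^TX)\big)\qquad\text{and}\qquad|X|_P^2\le e^{16}\tr(PXX^T)+\tfrac1{16}\tr(PX^TX).
\end{equation}

Write $B=\sum_jB_j$, where $B_j$ consists of the entries in direction $j$. The function
\[F(z)=\tr\big(B_je^{\theta(B-B_j+zB_j)}\big)\]
is a power series with non-negative coefficients. We have $F(0)=0$, because $B_j$ changes the $j$-th coordinate of a vertex while $B-B_j$ preserves it. Therefore
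\[\tr(B_je^{\theta B})=F(1)\le F'(1)=\theta Z(\theta)\,|B_j|_P^2.\]
Summing over $j$ gives $(\log Z)'(\theta)\le\theta\Delta$, where $\Delta=\sum_j|B_j|_P^2$. Since $Z(0)\le2^n$, it suffices to prove $\Delta\le(1-\gamma)n$.

The matrix $B_j^2$ is diagonal, and its entry at $x$ is at most $\kappa_\Phi(x,x^j)^2$. So the first inequality in \eqref{eq:norm} gives $\Delta\le n-\E[\tau_\Phi]$, and we are done if $\E[\tau_\Phi]\ge\gamma n$.

Otherwise, write $B_j=O_j+O_j^T$, where $O_j$ keeps the entries $(x,x^j)$ for which the edge is oriented from $x$ to $x^j$. Both $O_jO_j^T$ and $O_j^TO_j$ are diagonal with entries in $[0,1]$, and the entry of $\sum_jO_jO_j^T$ at $x$ is at most the out-degree $\out(x)$. By the definition of $U$, every $x\in Y$ satisfies $\out(x)\le\eta n+\tau_\Phi(x)/\delta$. Hence $\E[\out]\le2\eta n$, and the second inequality in \eqref{eq:norm} yields
\[\Delta\le4\sum_j|O_j|_P^2\le4e^{16}\cdot2\eta n+\frac n4=\frac{3n}4\le(1-\gamma)n.\qedhere\]
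\end{proof}

Since $\log\cosh\beta\ge\beta^2/2-\beta^4/12$, the two claims together imply
\[\frac{\gamma n\beta^2}2\le\log2+2\beta D+\frac{n\beta^4}{12}.\]
Let $Q=\gamma n\beta^2=10\beta(D+\sqrt n)$, and note that $Q\ge100$ and $\beta^2\le\gamma$. The right-hand side is at most $Q/100+Q/5+Q/12<Q/2$. This contradiction proves Proposition~\ref{prop:spectral}.\qed

\section{Proof of Proposition~\ref{prop:construct}}\label{sec:construct}

Throughout this section, let
\[u=n/K,\qquad R=\lfloor\log_2(K+1)\rfloor,\qquad g=\lceil3\log_2K\rceil+3.\]
Note that $4^g\ge64K^6$, and that $2R+g+1\le9\log K$ because $K\ge100$.

\subsection{Construction}

We will take $\Phi=\Phi'\otimes\Phi''$. The main part $\Phi'$ is the direct sum described in Section~\ref{sec:overview}. The random map $\Phi''$ takes care of directions that have a small effect on very many hyperplanes at once.

For $i\in[k]$ and a vertex $x$, let $\sigma_i^*(x)$ be the integer power of $2$ with $4|\ell_i(x)|\le\sigma_i^*(x)<8|\ell_i(x)|$. Let $\Sigma$ be the finite set of all these numbers, which we call \emph{scales}.

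\begin{definition}[States]\label{def:state}
A \emph{state} $\omega=(\omega_1,\dots,\omega_k)$ consists of a possibly empty list $\omega_i=(\sigma_{i1}\ge\dots\ge\sigma_{it_i})$ of scales for each $i\in[k]$, subject to the following condition. There exist numbers $p_{irj}$, for $i\in[k]$, $r\in[t_i]$ and $j\in[n]$, such that
\[0\le p_{irj}\le\min\Big(1,\frac{a_{ij}^2}{\sigma_{ir}^2}\Big),\qquad\sum_{j=1}^np_{irj}=2^{r-1}u,\qquad\sum_{i,r}p_{irj}\le1.\]
We fix one choice of these numbers for each state. We call $p_{irj}$ the \emph{load} that $\sigma_{ir}$ places on direction $j$. The total load of the state is $\Lambda(\omega)=u\sum_i(2^{t_i}-1)$.
\end{definition}

Since $\Lambda(\omega)\le n$, every list has length at most $R$. There is a state in which all lists are empty, and deleting scales from the end of a list turns a state into a state.

\begin{definition}[The map $\Phi'$]
For a state $\omega$, let $\Phi_\omega=\varphi_1\otimes\dots\otimes\varphi_k$, where
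\[\varphi_i=2^g\ell_i^{2R+g}\quad\text{if }t_i=0,\qquad\varphi_i=\sigma_{i1}^g\,\ell_i^{2(R-t_i)}\bigotimes_{r=1}^{t_i}\frac{\sigma_{ir}}4\,(\ell_i,\sigma_{ir})\quad\text{if }t_i\ge1.\]
Let $\Phi'=\bigoplus_\omega\Phi_\omega$, with the sum taken over all states.
\end{definition}

Each $\Phi_\omega$ is nowhere zero and has degree at most $(2R+g)k$, so the same holds for $\Phi'$.

To define $\Phi''$, we need some notation for a vertex $x$. Let $V_i(x)$ be the set of directions $j$ for which fewer than $u/8$ indices $j'\in[n]$ have $|a_{ij'}|$ between $|a_{ij}|$ and $|\ell_i(x)|$. Considering the largest and the smallest value of $|a_{ij}|$ for $j\in V_i(x)$, we see that $|V_i(x)|\le u/4$. Define
\[h_j(x)=\sum_{i\,:\,j\notin V_i(x)}\rho_{ij}(x)^2,\qquad T(x)=\{j\in[n]\mid h_j(x)\ge K^3\}.\]

\begin{lemma}\label{lem:random}
There are a polynomial map $\Phi''$ of degree at most $k$ and a set $\mathcal E$ of at most $e^{-K}2^n$ vertices such that $|T(x)|\le\tau_{\Phi''}(x)+u$ for all $x\notin\mathcal E$.
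\end{lemma}

\begin{proof}
Independently for each $i$, let $\nu_i$ be the absolute value of a uniformly random entry of $a_i$. Let $\Phi''=\bigotimes_i(\ell_i,\nu_i)$. Fix $x$ and $j\in T(x)$. If $j\notin V_i(x)$, then $\nu_i$ lies between $|a_{ij}|$ and $|\ell_i(x)|$ with probability at least $1/(8K)$. By Lemma~\ref{lem:angle}(2) and independence,
\[\E\big[\kappa_{\Phi''}(x,x^j)^2\big]\le\prod_{i\,:\,j\notin V_i(x)}\Big(1-\frac{\rho_{ij}(x)^2}{40K}\Big)\le e^{-K^2/40}.\]
By Markov's inequality, $\sum_{j\in T(x)}\kappa_{\Phi''}(x,x^j)^2$ exceeds $u$ with probability at most $Ke^{-K^2/40}\le e^{-K}$. Fix an outcome for which this happens for at most $e^{-K}2^n$ vertices $x$, and let $\mathcal E$ be the set of these vertices. For every other vertex, $\tau_{\Phi''}(x)\ge|T(x)|-u$.
\end{proof}

We take $\Phi''$ and $\mathcal E$ from Lemma~\ref{lem:random}. Then $\Phi=\Phi'\otimes\Phi''$ has degree at most $(2R+g+1)k\le9k\log K$.

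\subsection{Analysis}

Fix a vertex $x\notin\mathcal E$ for the rest of the section. We abbreviate $\ell_i=\ell_i(x)$, and similarly for $\rho_{ij}$, $\sigma_i^*$, $V_i$, $h_j$ and $T$. We also write $\tau=\tau_\Phi(x)$, which is at least $\tau_{\Phi'}(x)$ and at least $\tau_{\Phi''}(x)$.

From now on, $\P$ and $\E$ refer to a random state with distribution $\pi(\omega)=\|\Phi_\omega(x)\|^2/\|\Phi'(x)\|^2$. Comparing each factor $\varphi_i$ with the factor for the empty list, we find that $\pi(\omega)$ is proportional to
\begin{equation}\label{eq:weight}
\prod_{i\,:\,t_i\ge1}\bigg[\Big(\frac{\sigma_{i1}}{2|\ell_i|}\Big)^{2g}\prod_{r=1}^{t_i}w\Big(\frac{\sigma_{ir}}{|\ell_i|}\Big)\bigg],\qquad\text{where }w(y)=\frac{y^2(1+y^2)}{16}.
\end{equation}

\begin{definition}[High and low scales]
A scale $\sigma$ is \emph{high} for $i$ if $\sigma\ge|\ell_i|$, and \emph{low} for $i$ otherwise. For a state $\omega$, let $s_i$ be the number of high scales in $\omega_i$, which are its first $s_i$ entries. Let $I$ be the set of those $i$ for which $\omega_i$ consists of a single low scale.
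\end{definition}

Scales are powers of $2$, and $w(y)\le y^2/8$ for $y<1$. Hence for every $i$,
\begin{equation}\label{eq:low}
\sum_{\sigma\text{ low for }i}w\Big(\frac\sigma{|\ell_i|}\Big)\le\frac18\cdot\frac43=\frac16.
\end{equation}

We first bound the expected total load in terms of $\tau$, treating high and low scales separately. Afterwards, we use the total load to control the directions that carry little load.

\subsubsection{High scales}

The load placed by high scales is visible in the turning.

\begin{lemma}\label{lem:high}
We have $u\sum_i\E[2^{s_i}-1]\le6\tau$.
\end{lemma}

\begin{proof}
For a state $\omega$, let $z_j=\sum_i\sum_{r\le s_i}p_{irj}\in[0,1]$. Lemma~\ref{lem:angle}(1) gives
\[\kappa_{\Phi_\omega}(x,x^j)^2\le\prod_i\prod_{r\le s_i}\Big(1-\frac{p_{irj}}5\Big)\le e^{-z_j/5}\le1-\frac{z_j}6.\]
By Lemma~\ref{lem:sum}, we obtain $1-\kappa_{\Phi'}(x,x^j)^2\ge\E[z_j]/6$. Now sum over $j$, using $\sum_jz_j=u\sum_i(2^{s_i}-1)$.
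\end{proof}

\subsubsection{Low scales}

A low scale in the first position of a list is heavily penalized in \eqref{eq:weight}.

\begin{lemma}\label{lem:first}
We have $u\,\E[|I|]\le2\tau+4u$.
\end{lemma}

\begin{proof}
Consider a state, an index $i\in I$, and the scale $\sigma$ with $\omega_i=(\sigma)$. Call a direction $j$ \emph{useful} for $i$ if $j\notin V_i$ and $\sigma^2\le4Ka_{ij}^2$. The scale $\sigma$ places load at most $u/4$ on $V_i$, and load at most $n/(4K)=u/4$ on the directions with $\sigma^2>4Ka_{ij}^2$. So it places load at least $u/2$ on useful directions. Since each direction carries load at most $1$ in total,
\begin{equation}\label{eq:useful}
\frac u2\,|I|\le|T|+\sum_{j\notin T}\big|\{i\in I\mid j\text{ is useful for }i\}\big|.
\end{equation}

Let $\sigma$ be low for $i$. Deleting $\sigma$ maps the states with $\omega_i=(\sigma)$ injectively to states, so \eqref{eq:weight} gives
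\[\P[\omega_i=(\sigma)]\le\Big(\frac\sigma{2|\ell_i|}\Big)^{2g}w\Big(\frac\sigma{|\ell_i|}\Big)\le4^{-g}\,\frac{\sigma^4}{\ell_i^4}.\]
If $j$ is useful, then $\sigma^2/\ell_i^2\le\min(1,4Ka_{ij}^2/\ell_i^2)\le4K\rho_{ij}$. Summing over the powers of $2$ with this property, we get
\[\P[i\in I\text{ and }j\text{ is useful for }i]\le2\cdot4^{-g}(4K\rho_{ij})^2\le\frac{\rho_{ij}^2}{K^4}.\]
This probability is zero if $j\in V_i$. So for $j\notin T$, the corresponding term in \eqref{eq:useful} has expectation at most $h_j/K^4\le1/K$. Thus $\frac u2\E[|I|]\le|T|+u\le\tau+2u$, where we used Lemma~\ref{lem:random}.
\end{proof}

The other low scales increase the expected load by only a constant factor.

\begin{lemma}\label{lem:load}
We have $\E[\Lambda]\le24\tau+12u$.
\end{lemma}

\begin{proof}
Fix $i$. For a state $\omega$ with $t_i\ge1$, let $\omega'$ be the state obtained by truncating $\omega_i$ to length $t'=\max(s_i,1)$. The states $\omega$ that give the same $\omega'$ arise from $\omega'$ by appending some number $v\ge0$ of low scales to its $i$-th list. This does not change the first scale, so by \eqref{eq:weight} and \eqref{eq:low},
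\[\sum_{\omega\,\mapsto\,\omega'}\pi(\omega)\,2^{t_i(\omega)}\le\pi(\omega')\,2^{t'}\sum_{v\ge0}\Big(\frac26\Big)^v\le3\,\pi(\omega')\,(2^{t'}-1).\]
In the state $\omega'$, either $s_i=t'$, or $t'=1$ and $i\in I$. Summing over $\omega'$ therefore gives
\[\E[2^{t_i}-1]\le3\,\E[2^{s_i}-1]+3\,\P[i\in I].\]
Multiply by $u$, sum over $i$, and apply Lemmas~\ref{lem:high} and~\ref{lem:first}.
\end{proof}

\subsubsection{Directions with little load}

For a state $\omega$, let $J(\omega)$ be the set of directions that carry load at most $1/2$ in total. Then $n-|J(\omega)|\le2\Lambda(\omega)$. Define
\[N_i(\omega)=\sum_{j\in J(\omega)}\rho_{ij},\]
and call $i$ \emph{heavy} in $\omega$ if $N_i(\omega)\ge128u$. If $N_i(\omega)$ is much larger than the load placed by $\omega_i$, then this list can be extended, and the extended state is much more likely. This gives the following bound.

\begin{lemma}\label{lem:heavy}
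We have $\E\big[\sum_{i\text{ heavy}}N_i\big]\le274\,\E[\Lambda]$.
\end{lemma}

\begin{proof}
Fix $i$, and let $\omega$ be a state in which $i$ is heavy. Write $N=N_i(\omega)$ and $t=t_i(\omega)$. Let $v\ge0$ be the smallest integer with $N<128\cdot2^{t+v}u$. Then $t+v\ge1$, and so
\begin{equation}\label{eq:heavy}
N\le256\,(2^{t+v}-1)\,u.
\end{equation}
Let $\omega^+$ be obtained from $\omega$ by inserting $v$ copies of $\sigma_i^*$ into $\omega_i$, keeping the list in non-increasing order.

We check that $\omega^+$ is a state. This is clear for $v=0$. For $v\ge1$, minimality gives $N\ge64\cdot2^{t+v}u$. We keep the loads of all other lists, and those of the scales in $\omega_i$ that exceed $\sigma_i^*$, whose positions are unchanged. For each remaining position $r\le t+v$ of the new list, set
\[p_{irj}=\frac{2^{r-1}u}{N}\,\rho_{ij}\quad\text{for }j\in J(\omega),\qquad p_{irj}=0\quad\text{for }j\notin J(\omega).\]
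Then $\sum_jp_{irj}=2^{r-1}u$. The new loads on a direction $j\in J(\omega)$ add up to at most $\rho_{ij}/64$. This is less than $1/2$, and it is at most $a_{ij}^2/(\sigma_i^*)^2$ because $\sigma_i^*<8|\ell_i|$. All scales in the remaining positions are at most $\sigma_i^*$, so the conditions of Definition~\ref{def:state} hold.

Next, $\pi(\omega^+)\ge16^v\pi(\omega)$. Indeed, each inserted scale contributes a factor of at least $w(4)=17$ in \eqref{eq:weight}. The factor $(\sigma_{i1}/(2|\ell_i|))^{2g}$ does not decrease if $t\ge1$, and it is at least $1$ if it is newly created.

For each fixed $v$, the map $\omega\mapsto\omega^+$ is injective, and $t_i(\omega^+)=t+v$. Together with \eqref{eq:heavy}, this shows
\[\E\big[N_i\cdot1_{i\text{ heavy}}\big]\le\sum_{v\ge0}16^{-v}\cdot256\,u\,\E[2^{t_i}-1]\le274\,u\,\E[2^{t_i}-1].\]
Summing over $i$ proves the lemma.
\end{proof}

\subsection{Completing the proof}

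By Lemmas~\ref{lem:load} and~\ref{lem:heavy}, there is a state $\omega$ with
\[2\Lambda(\omega)+\sum_{i\text{ heavy in }\omega}N_i(\omega)\le276\,(24\tau+12u)\le10^4(\tau+u).\]
Let $J$ be obtained from $J(\omega)$ by removing every direction $j$ with $\rho_{ij}=1$ for some heavy $i$. Each heavy $i$ removes at most $N_i(\omega)$ directions, so $n-|J|\le10^4(\tau+u)$. This is property (1). If $\rho_{ij}=1$ for some $j\in J$, then $i$ is not heavy, and hence $\sum_{j\in J}\rho_{ij}\le N_i(\omega)<128u$. This is property (2), and Proposition~\ref{prop:construct} is proved.\qed

\appendix

\section{Proofs of the preliminary lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
By the triangle inequality and the Cauchy--Schwarz inequality,
\[|\ang{\Phi(x),\Phi(y)}|\le\sum_\omega\kappa_{\Phi_\omega}(x,y)\,\|\Phi_\omega(x)\|\,\|\Phi_\omega(y)\|\le\Big(\sum_\omega\kappa_{\Phi_\omega}(x,y)^2\|\Phi_\omega(x)\|^2\Big)^{1/2}\|\Phi(y)\|.\]
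Divide by $\|\Phi(x)\|\,\|\Phi(y)\|$ and square.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:angle}]
Let $\mu=\max(|\ell(x)|,\sigma,|a_j|)$. Since $|\ell(x)-\ell(x^j)|=2|a_j|$, we have $|\ell(x^j)|\le3\mu$ and
\[1-\kappa_\varphi(x,x^j)^2=\frac{4a_j^2\sigma^2}{(\ell(x)^2+\sigma^2)(\ell(x^j)^2+\sigma^2)}\ge\frac{2a_j^2\sigma^2}{5\mu^2(\ell(x)^2+\sigma^2)}.\]
If $\sigma\ge|\ell(x)|$, this is at least $a_j^2/(5\max(\sigma,|a_j|)^2)$, which proves (1). It also proves (2) when $|\ell(x)|\le\sigma\le|a_j|$. If instead $|a_j|\le\sigma\le|\ell(x)|$, the right-hand side is at least $a_j^4/(5\ell(x)^4)$.
\end{proof}

For Lemma~\ref{lem:section} we use the following standard facts, see \cite{Stanley75} and \cite[Chapter~II]{StanleyBook}. Let $\Gamma$ be the boundary complex of a simplicial polytope of dimension $d$, with $h$-vector $(h_0,\dots,h_d)$. Then $\Gamma$ has $h_0+\dots+h_d$ facets, and $h_r=h_{d-r}$ for all $r$. The face ring $\R[\Gamma]$ is Cohen--Macaulay of dimension $d$. Thus, for $d'\le d$, its quotient by $d'$ generic linear forms has Hilbert series $(\sum_rh_rz^r)/(1-z)^{d-d'}$. The boundary complex of the $n$-dimensional cross-polytope has $\sum_rh_rz^r=(1+z)^n$.

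\begin{proof}[Proof of Lemma~\ref{lem:section}]
Let $d=n-M$ and $Q=L\cap[-1,1]^n$. We may assume that $d\ge1$ and that $Q$ is non-empty. If $L$ meets an $M$-dimensional face, then it does so in a single point of the relative interior, since otherwise it would meet the boundary of the face. This point is a vertex of $Q$. Conversely, every vertex of $Q$ lies on a face of dimension at most $M$, so exactly $d$ of the $2n$ inequalities $\pm x_j\le1$ are tight at it. Hence $Q$ is a simple polytope of dimension $d$, and we need to bound its number of vertices.

Let $\Gamma$ be the boundary complex of the dual of $Q$. Its facets correspond to the vertices of $Q$, and its faces are the sets of inequalities that are simultaneously tight somewhere on $Q$. The inequalities $x_j\le1$ and $-x_j\le1$ are never both tight. So $\Gamma$ is a subcomplex of the boundary complex $\Gamma_0$ of the $n$-dimensional cross-polytope, and $\R[\Gamma]$ is a graded quotient of $\R[\Gamma_0]$. Dividing both rings by the same $d$ generic linear forms shows that $h_r(\Gamma)$ is at most the coefficient of $z^r$ in $(1+z)^n/(1-z)^M$.

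Let $d_0=\lfloor d/2\rfloor\le n/2$. By the symmetry of the $h$-vector, the number of vertices of $Q$ is at most
\[2\sum_{r=0}^{d_0}h_r(\Gamma)\le2\sum_{s=0}^{d_0}\binom ns\binom{d_0-s+M}M.\]
Let $\theta=\sqrt{M/n}\le1$. For integers $y\ge0$ we have $\binom{y+M}M\le(y+M)^M/M!\le\theta^{-M}e^{\theta(y+M)}$. So the last expression is at most
\[2\theta^{-M}e^{M}\sum_{s=0}^n\binom nse^{\theta(n/2-s)}=2\theta^{-M}e^M\,2^n\cosh^n(\theta/2)\le2e^{9M/8}\,\theta^{-M}2^n\le2^n\big(7\sqrt{n/M}\big)^M.\qedhere\]
\end{proof}

\end{document}
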